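\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\newtheorem{claim}{Claim}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rgr}{rgr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}

\title[PRESCRIBED RANK GRADIENT]{PRESCRIBED RANK GRADIENT IN UNIFORMLY CO-FINAL TOWERS OF 3-MANIFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every sufficiently small real number $t\geq 0$ is the rank gradient of a co-final tower over any given finite volume hyperbolic 3-manifold. The towers are co-final at all base points simultaneously, so in the closed case their injectivity radii tend to infinity. The same holds for every irreducible 3-manifold with empty or toroidal boundary that has a hyperbolic JSJ piece, whereas over a graph manifold all such towers have rank gradient zero. In the former case it follows that the costs of the free ergodic actions of the fundamental group contain an interval.
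\end{abstract}

\maketitle

\section{INTRODUCTION}

Write $\rk(G)$ for the least number of generators of a finitely generated group $G$. A \textit{tower} in $G$ is a decreasing sequence $\{G_j\}$ of subgroups of finite index. Its \textit{rank gradient} (Lackenby, \cite{La}) is
$$\rgr(G,\{G_j\})=\lim_{j\to\infty}\frac{\rk(G_j)-1}{[G:G_j]},$$
where the sequence on the right is non-increasing by Schreier's inequality. A tower is \textit{co-final} if $\bigcap_j G_j=\{1\}$. We call it \textit{uniformly co-final} if for each $\gamma\neq1$ some $G_j$ contains no conjugate of $\gamma$. Co-final towers of normal subgroups have this property. We use the same words for towers of covering spaces. Over a closed hyperbolic manifold, a tower is uniformly co-final exactly when the injectivity radii of the covers tend to infinity.

Here is some of the earlier work on hyperbolic 3-manifolds.
\begin{itemize}
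\item[(1)] Gir\~ao (\cite{Gi1}) found co-final towers of positive rank gradient when the fundamental group has finite index in the reflection group of an ideal right-angled polyhedron. He treated compact right-angled polyhedra in \cite{Gi2}.
\item[(2)] Cyclic towers dual to non-fibered classes have positive rank gradient (DeBlois, Friedl and Vidussi, \cite{DFV}). These are not co-final.
\item[(3)] Virtual fibering (\cite{Ag}, \cite{Wi}) gives co-final regular towers of rank gradient zero.
\item[(4)] There are co-final regular towers in which the Heegaard genus grows linearly (Long, Lubotzky and Reid, \cite{LLR}).
\end{itemize}
In \cite{Gi1} the rank is detected by the first Betti number. This cannot work in a uniformly co-final tower, where that number grows sublinearly (\cite{Fa}, \cite{LL}). We are interested in the following problem.

\begin{question}\label{which}
Which 3-manifolds have uniformly co-final towers of positive rank gradient, and which values does the gradient take?
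\end{question}

Throughout, $M$ is a compact, connected, orientable, irreducible 3-manifold with infinite fundamental group, whose boundary is empty or consists of incompressible tori. By geometrization, either some JSJ piece of $M$ (possibly $M$ itself) has hyperbolic interior of finite volume, or $M$ is a \textit{graph manifold}, that is, a union of Seifert manifolds along incompressible tori.

\begin{mainthm}
If $M$ has a hyperbolic JSJ piece, then there is $c>0$ such that every $t\in[0,c)$ is the rank gradient of a uniformly co-final tower of finite sheeted covers of $M$. Moreover, some co-final tower of regular covers has rank gradient at least $c$.

If $M$ is a graph manifold, then every uniformly co-final tower has rank gradient zero.
\end{mainthm}

Compared with the main theorem of \cite{Gi1}, this removes the hypothesis on reflection groups, strengthens co-finalness, and prescribes the value of the gradient.

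The theorem has a consequence for the \textit{cost} of group actions (\cite{Ga}). If $\{G_j\}$ is uniformly co-final, then $G$ acts freely and ergodically on $\varprojlim G/G_j$. Ab\'ert and Nikolov (\cite[Theorem 1]{AN}) proved that this action has cost $1+\rgr(G,\{G_j\})$.

\begin{corollary}
If $M$ has a hyperbolic JSJ piece, then every number in $[1,1+c)$ is the cost of a free ergodic profinite action of $\pi_1(M)$.
\end{corollary}

Gaboriau's fixed price problem asked whether all free actions of a group have the same cost. A recent preprint \cite{Op} constructs an amalgamated product for which they do not. The corollary gives a continuum of costs among ergodic actions, where convex combinations of actions are not available.

The idea of the proof is the following. We never compute a rank exactly. We first show that certain congruence covers, cut open along a surface, have rank comparable to their degree. We call them \textit{standard blocks}. Let $f(s)$ be the infimum of the normalized rank over all covers in which standard blocks make up a proportion greater than $s$. An inequality of Weidmann gives $f(s)\geq s$, and virtual fibering gives $f(0)=0$. Splicing covers together shows that $f$ is convex, and the intermediate value theorem then lets us steer a tower towards any small $t$. The closest precedent we know for prescribing a gradient by cutting and pasting covers is the work of Bergeron and Gaboriau \cite{BG} on Betti numbers in non-normal towers.

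Section 2 lists the results we quote and defines standard blocks. Section 3 deduces Theorem \ref{main} from three claims, which are proved in sections 4, 5 and 6. Section 7 discusses what remains open.

\section{SET UP}

``Almost all'' means all but finitely many. We use the following known results.

\begin{itemize}
\item[(F1)] Let $\Gamma$ be the group of an orientable finite volume hyperbolic 3-manifold. Then $\Gamma$ contains a quasi-Fuchsian closed orientable surface group without parabolics (\cite{KM}, \cite{MZ}, \cite{BC}). Finitely generated subgroups of $\Gamma$ are separable, and every geometrically finite subgroup is a retract of a finite index subgroup (\cite{Ag}, \cite{Wi}, \cite{CDW}; see \cite{AFW}).

\item[(F2)] If $M$ has a hyperbolic JSJ piece $J$, then $M$ is virtually fibered (\cite{Ag}, \cite{Wi}, \cite{PW}). Finite index subgroups of $\pi_1(J)$ are separable in $\pi_1(M)$ (\cite[Theorem A]{WZ}, applied to the double if $\partial M\neq\emptyset$). By (F1), so are all finitely generated subgroups of $\pi_1(J)$.

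\item[(F3)] (Thurston; see \cite{Mo}, \cite{Th}.) Let $P$ be a compact, orientable, irreducible, atoroidal 3-manifold with incompressible boundary, no essential annuli and $\chi(P)<0$. With its boundary tori removed, $P$ has a complete finite volume hyperbolic metric with totally geodesic boundary. Every finitely generated $V<\pi_1(P)$ is geometrically finite. If the limit set of $V$ does not lie in a circle, the boundary of its convex core has area $-4\pi\chi(V)$.

\item[(F4)] (Salehi Golsefidy and Varj\'u, \cite[Theorem 1]{SV}.) Let $A$ be a subgroup of $\mathrm{GL}_d(\Z[1/q_0])$ with a fixed finite symmetric generating set. If the identity component of its Zariski closure is perfect, then the Cayley graphs of its reductions modulo square-free integers prime to $q_0$ are expanders.

\item[(F5)] (Weidmann, \cite{We}; see also \cite[\S10]{BS}.) Let $G$ be the fundamental group of a finite graph of finitely generated groups, with edge groups non-trivial and proper in the adjacent vertex groups. Suppose that segments of length greater than $k\geq1$ in the Bass--Serre tree have trivial stabilizer. Then, summing over vertices and unoriented edges,
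$$\sum_v\rk(G_v)\leq(2k+1)\rk(G)+2\sum_e\rk(G_e).$$
\end{itemize}

We also use Klein's combination theorem in the following form. If $\Sigma<\Gamma$ is a surface group as in (F1), and $h\in\Gamma$ is a high power of a loxodromic element with fixed points outside the limit set of $\Sigma$, then $\Sigma$ and $h\Sigma h^{-1}$ generate their free product, which is geometrically finite.

For the rest of this section, $H$ is a hyperbolic JSJ piece of $M$, and $\Gamma=\pi_1(H)<G=\pi_1(M)$.

\subsection*{Two surfaces}
Let $F$ be a closed, orientable, embedded, incompressible surface in a finite cover of $H$, not necessarily connected. We call $F$ \textit{acylindrical} if the stabilizers of the components of its preimage in $\HH^3$ contain no parabolics and have pairwise trivial intersections.

The pieces obtained by cutting along such a surface have no essential annuli, so (F3) applies to them. The group of a non-torus boundary component of a piece is malnormal in the group of the piece. It is proper, because the piece is not a product. Hence it has infinite index.

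The next lemma uses separability in the manner of Long and Niblo (\cite{LN}).

\begin{lemma}\label{surfaces}
There are a finite cover $H_0\to H$, a homomorphism $\psi:\pi_1(H_0)\to\SL_2(\Z)$, and acylindrical surfaces $F$ and $S_0$ in $H_0$, which may intersect, such that:
\begin{itemize}
\item[(1)] the dual graph of $F$ is bipartite, and $\psi$ maps the group of each component of $F$ onto a non-abelian free group;
\item[(2)] $S_0$ is connected and non-separating, and $\psi(\pi_1(S_0))=1$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose a geometrically finite free product $\Sigma_1*\Sigma_2<\Gamma$ of quasi-Fuchsian surface groups, and a finite index subgroup $\Gamma_1<\Gamma$ retracting onto it. Compose the retraction with the projection to $\Sigma_1$, and then with a surjection onto a free subgroup of rank two of $\SL_2(\Z)$. This defines $\psi$ on $\Gamma_1$.

Let $C_i$ be the closed 1-neighborhood of the convex hull of the limit set of $\Sigma_i$. Since $C_i/\Sigma_i$ is compact, the elements $\gamma\in\Gamma_1$ with $\gamma C_i\cap C_i\neq\emptyset$ form finitely many double cosets of $\Sigma_i$. By separability, some finite index subgroup $U_i<\Gamma_1$ contains $\Sigma_i$ and misses the other double cosets. Then $C_i/\Sigma_i$, a surface times an interval, embeds in $\HH^3/U_i$. Its middle surface $F_i$ is acylindrical, since a non-trivial element preserving two translates of $C_i$ would have its axis in both.

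A subgroup $U_1'<U_1$ of index at most two preserves the 2-coloring of the tree dual to $F_1$. By separability there is a finite quotient $U_2/U_2'$ in which the edge group of the splitting along $F_2$ remains proper in the vertex group on each side. In $\HH^3/U_2'$, every vertex of the dual graph of the preimage of $F_2$ has valence at least two. Thus some component of this preimage is non-separating, and all its elevations to further finite covers are non-separating too.

Take $\pi_1(H_0)=U_1'\cap U_2'$. Let $F$ be the full preimage of $F_1$, and let $S_0$ be one of these elevations.
\end{proof}

\subsection*{Congruence quotients}
After lifting and conjugating the holonomy, we have $\Gamma<\SL_2(\mathcal O)$. Here $\mathcal O=\mathcal O_k[1/q_0]$, and $k\subset\mathbb C$ is a Galois number field. Let $\mathcal P$ be the infinite set of primes $p\geq5$ that split completely in $k$ and do not divide $q_0$. For each $p\in\mathcal P$ fix a ring homomorphism $\mathcal O\to\F_p$. Reducing a matrix and its complex conjugate gives
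$$\pi_p:\Gamma\longrightarrow Q_p=\PSL_2(\F_p)\times\PSL_2(\F_p),\qquad \gamma\longmapsto(\gamma,\bar\gamma)\bmod p.$$
For a product $q$ of distinct primes of $\mathcal P$, let $\pi_q:\Gamma\to Q_q=\prod_{p\mid q}Q_p$ be the product map.

\begin{lemma}\label{onto}
Given any one of the subgroups below, the corresponding statement holds for almost all $p\in\mathcal P$.
\begin{itemize}
\item[(1)] A non-abelian free subgroup of $\SL_2(\mathcal O)$ maps onto $\PSL_2(\F_p)$.
\item[(2)] If $A<\Gamma$ contains a closed hyperbolic surface group with infinite index, then $\pi_p(A)=Q_p$.
\item[(3)] If $T<\Gamma$ is isomorphic to $\Z^2$, then $T\cap\ker\pi_p=pT$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) By Dickson's classification, a proper subgroup of $\PSL_2(\F_p)$ satisfies the law $[[x,y],[z,w]]^{60}=1$. In the free group this word takes a value other than $\pm I$, and that value survives modulo almost all $p$.

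(2) By (1), $A$ maps onto both factors. If it does not map onto the product, then by Goursat's lemma its image is the graph of an automorphism of $\PSL_2(\F_p)$. Such an automorphism comes from $\mathrm{PGL}_2(\F_p)$, so it preserves $\tr^2$. If this happens for infinitely many $p$, then $\tr^2$ is real on $A$. The non-elementary group $A$ is then not Zariski dense in the real algebraic group $\SL_2(\mathbb C)$, so it preserves a circle. This is impossible, because a closed surface subgroup of a Fuchsian group has finite index.

(3) Up to signs, a basis of $T$ is sent by $\gamma\mapsto(\gamma,\bar\gamma)$ to $\exp\xi$ and $\exp\eta$, where $\xi,\eta$ are commuting nilpotent matrices. They are linearly independent over $\mathbb C$ because the cusp shape is not real. They stay independent modulo almost all $p$. For such $p$, the element $\exp(a\xi+b\eta)$ reduces to the identity exactly when $p$ divides $a$ and $b$.
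\end{proof}

Remove finitely many primes from $\mathcal P$ so that, for every piece $P$ of $H_0$ cut along $F$ and every $p\in\mathcal P$, the group $\pi_1(P)$ maps onto $Q_p$ under $\pi_p$ and onto $\PSL_2(\F_p)$ under $\psi$. Groups belonging to different primes have no composition factor in common. So a group that maps onto each of several of them maps onto their product.

\subsection*{Standard blocks}
Fix a large prime $\ell\in\mathcal P$; how large is specified at the end of section 4. Let $N\to H_0$ be the cover given by the kernel of $\pi_1(H_0)\to\PSL_2(\F_\ell)$, the reduction of $\psi$. The surface $S_0$ lifts homeomorphically to a non-separating acylindrical surface $S\subset N$. In particular the genus $g$ of $S$ does not depend on $\ell$. Let $B$ be $N$ cut along $S$.

By Lemma \ref{onto}, there is a cofinite subset $\mathcal P'\subset\mathcal P\setminus\{\ell\}$ such that for each $p\in\mathcal P'$:
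\begin{itemize}
\item $\pi_p(\pi_1(B))=Q_p$;
\item $T\cap\ker\pi_p=pT$ for the group $T$ of each boundary torus of $N$;
\item $p$ exceeds the number of these tori.
\end{itemize}
For a product $q>1$ of distinct primes of $\mathcal P'$, let $B_q\to B$ be the regular cover with group $\pi_1(B)\cap\ker\pi_q$. Its degree is $|Q_q|$.

By (F2) there is a finite index subgroup of $G$ whose intersection with $\Gamma$ is $\pi_1(N)$. It defines a cover $M'\to M$ having $N$ as a JSJ piece.

Let $X\to M'$ be a connected finite cover, and write $\deg X$ for its degree over $M'$. The components of the preimage of $S$ are the \textit{walls} of $X$. The components of the induced cover of $B$ are the \textit{blocks} of $X$. A block is \textit{standard} if it is isomorphic to some $B_q$ as a cover of $B$. Let $D(X)$ be the sum of the degrees over $B$ of the standard blocks, and put
$$\lambda(X)=\frac{D(X)}{\deg X}\in[0,1],\qquad \rho(X)=\frac{\rk(\pi_1(X))-1}{\deg X}.$$
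By Schreier's inequality, $\rho$ does not increase on passing to a finite cover.

\section{MAIN THEOREM}

\begin{theorem}\label{main}
If $M$ has a hyperbolic JSJ piece, then there is $c>0$ such that every $t\in[0,c)$ is the rank gradient of a uniformly co-final tower of finite sheeted covers of $M$. Moreover, some co-final tower of regular covers has rank gradient at least $c$.

If $M$ is a graph manifold, then every uniformly co-final tower has rank gradient zero.
\end{theorem}

\begin{proof}
Suppose first that $M$ has a hyperbolic piece, and keep the notation of section 2. All covers in this proof are finite and connected, and $X$ denotes a cover of $M'$. We rely on three claims.

\begin{claim}\label{lower}
If $\ell$ is large enough, then $\rho(X)\geq\lambda(X)$ for every $X$.
\end{claim}

\begin{claim}\label{splice}
Let $X_1$ and $X_2$ be covers of $X$, let $a\in[0,1]$ and let $\varepsilon>0$. Then $X$ has a cover $Y$ with
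\begin{align*}
\rho(Y)&\leq a\rho(X_1)+(1-a)\rho(X_2)+\varepsilon,\\
\lambda(Y)&\geq a\lambda(X_1)+(1-a)\lambda(X_2)-\varepsilon.
\end{align*}
\end{claim}

\begin{claim}\label{cofinal}
Given $X$ and $\gamma\in G\setminus\{1\}$, there is a finite index normal subgroup $K\lhd G$ with $\gamma\notin K$ such that the cover $X_K$ with group $\pi_1(X)\cap K$ satisfies $\lambda(X_K)\geq\lambda(X)$. For $X=M'$ one can take $\lambda(X_K)=1$.
\end{claim}

For $0\leq s<\lambda(X)$ define
$$f_X(s)=\inf\{\rho(Y): Y\text{ covers }X\text{ and }\lambda(Y)>s\}.$$
Claim \ref{lower} gives $f_X(s)\geq s$. Claim \ref{splice} shows that $f_X$ is convex, since the strict inequality $\lambda(Y)>s$ absorbs the error $\varepsilon$.

By (F2), $X$ is virtually fibered. Cyclic covers dual to a fiber have bounded rank, so $X$ has covers $X_2$ with $\rho(X_2)$ arbitrarily small. Apply Claim \ref{splice} to these, with $X_1=X$ and with $a$ slightly larger than $s/\lambda(X)$. We get
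$$f_X(s)\leq s\,\rho(X)/\lambda(X).$$
Hence $f_X(0)=0$, and $f_X$ is continuous on all of $[0,\lambda(X))$.

Fix $t\in[0,1)$. Call $X$ \textit{good} if $f_X(s)>t$ for some $s<\lambda(X)$. A good cover has $\rho(X)>t$. Claim \ref{cofinal} provides a cover $M_0$ of $M'$ with $\lambda(M_0)=1$, and it is good because $f_{M_0}(s)\geq s$.

List the non-trivial elements of $G$ as $\gamma_1,\gamma_2,\dots$, and suppose that a good cover $X=M_{j-1}$ has been constructed. By the intermediate value theorem there is $s<\lambda(X)$ with
$$t<f_X(s)<t+1/j.$$
Choose a cover $Y$ of $X$ with $\lambda(Y)>s$ and $\rho(Y)<t+1/j$. Apply Claim \ref{cofinal} to $Y$ and $\gamma_j$, and set $M_j=Y_K$. Then $\lambda(M_j)>s$. Every cover of $M_j$ is a cover of $X$, so $f_{M_j}(s)\geq f_X(s)>t$. Thus $M_j$ is good, and
$$t<\rho(M_j)\leq\rho(Y)<t+1/j.$$
Since $\pi_1(M_j)<K$, it contains no conjugate of $\gamma_j$. The tower $\{M_j\to M\}$ is therefore uniformly co-final. Its rank gradient is $ct$, where $c=1/[G:\pi_1(M')]$. This proves the first assertion.

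For the regular tower, start from $M_0$ and apply only Claim \ref{cofinal}, to $\gamma_1,\gamma_2,\dots$ in turn. We obtain normal subgroups $K_j\lhd G$ and covers $X_j$ with $\lambda(X_j)=1$ and
$$\pi_1(X_j)<G_j:=K_1\cap\dots\cap K_j.$$
The normal tower $\{G_j\}$ is co-final. By Schreier's inequality and Claim \ref{lower}, $(\rk(G_j)-1)/[G:G_j]\geq c\rho(X_j)\geq c$.

Finally, let $M$ be a graph manifold, and let $\{G_j\}$ be a uniformly co-final tower in $G=\pi_1(M)$. In each Seifert piece $J$, a regular fiber generates an infinite cyclic normal subgroup $\langle h_J\rangle$ of $\pi_1(J)$. Fix $m$. For large $j$, the group $G_j$ contains no conjugate of any $h_J^i$ with $1\leq i\leq m$.

In the corresponding cover, consider a component of degree $d$ over $J$. Its group meets $\langle h_J\rangle$ with index at least $m$, so its image in $\pi_1(J)/\langle h_J\rangle$ has index at most $d/m$. Its rank is therefore at most $(1+\rk(\pi_1(J)))d/m$. Each component over a cutting torus also has degree at least $m$. By van Kampen's theorem, $\rk(G_j)\leq C[G:G_j]/m$, where $C$ depends only on $M$. Letting $m\to\infty$ finishes the proof.
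\end{proof}

\section{LOWER BOUNDS ON THE RANK}

Let $\ell\in\mathcal P$ be arbitrary for the moment, and let $q$ be a product of distinct primes of $\mathcal P\setminus\{\ell\}$. Put
$$\Gamma(\ell,q)=\ker\big(\pi_1(H_0)\to\PSL_2(\F_\ell)\times Q_q\big),\qquad n=|\PSL_2(\F_\ell)|\,|Q_q|.$$
Claim \ref{lower} will follow from (F5) and the next estimate.

\begin{proposition}\label{linear}
There is $\kappa>0$, independent of $\ell$ and $q$, such that $\rk(\Gamma(\ell,q))\geq\kappa n$.
\end{proposition}

Let $P$ be one of the finitely many pieces of $H_0$ cut along $F$. Give it the metric of (F3), so that $\partial P$ now denotes its compact geodesic boundary. By the choice of $\mathcal P$, the preimage $P'$ of $P$ in the cover defined by $\Gamma(\ell,q)$ is connected and has degree $n$.

Restriction of scalars places the representation
$$\pi_1(P)\to\SL_2(\mathcal O)\times\SL_2(\Z),\qquad \gamma\mapsto(\gamma,\psi(\gamma)),$$
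inside some $\mathrm{GL}_d(\Z[1/q_0])$. The Zariski closure of the image lies in a product of copies of $\SL_2(\mathbb C)$. It projects onto each copy, because each projection contains a non-abelian free group. So its identity component is semisimple. The deck group of $P'\to P$ is a quotient of the reduction modulo $\ell q$. By (F4), the Cayley graphs of these deck groups are expanders. Expansion of infinite index subgroups in congruence quotients was used to bound Heegaard genus in \cite{LLR}.

We first record a standard consequence of expansion. For a function $\mu$ of bounded variation on $P'$, let $\|D\mu\|$ be its total variation in the interior. Boundary values are understood as traces.

\begin{lemma}\label{poincare}
There is $C_0\geq1$, independent of $\ell$ and $q$, such that for each such $\mu$ there is $m\in\mathbb R$ with
$$\int_{\partial P'}|\mu-m|\leq C_0\|D\mu\|.$$
\end{lemma}

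\begin{proof}
Cover a compact core of $P$ containing $\partial P$ by finitely many small balls, and half-balls centered on $\partial P$, with connected union. Their lifts $U$ to $P'$ are the vertices of a graph, in which overlapping lifts are adjacent. These graphs have bounded valence and are uniformly quasi-isometric to the Cayley graphs above, so they are expanders.

Let $\mu_U$ be the mean of $\mu$ on $U$. By the local Poincar\'e inequality, the sum of $|\mu_U-\mu_{U'}|$ over adjacent pairs is $O(\|D\mu\|)$. If $m$ is a median of the $\mu_U$, expansion gives $\sum_U|\mu_U-m|=O(\|D\mu\|)$. The trace inequality on half-balls gives $\sum_U\int_{U\cap\partial P'}|\mu-\mu_U|=O(\|D\mu\|)$. All the implied constants are uniform, and the last two estimates prove the lemma.
\end{proof}

For a finitely generated $V<\pi_1(P')$ put $b(V)=\max\{0,-\chi(V)\}$. Thus $b(V)=-\chi(V)$ unless $V$ is trivial. Let $P_V\to P'$ be the cover with group $V$. We call the fundamental groups $E$ of the components of $\partial P_V$ the \textit{boundary groups} of $V$, and we put $b_\partial(V)=\sum_E b(E)$.

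\begin{lemma}\label{peripheral}
The boundary groups of $V$ are finitely generated. There is $\delta\in(0,1)$, independent of $\ell$, $q$ and $V$, such that
$$b(V)\leq n/2\quad\Longrightarrow\quad b_\partial(V)\leq(2-\delta)\,b(V).$$
\end{lemma}

\begin{proof}
If $V$ is elementary, its boundary groups are cyclic. Suppose that $V$ is non-elementary with limit set in a circle. If this circle bounds a boundary plane of the universal cover of $P$, then one boundary group is $V$ and the others are trivial. Otherwise each boundary group has at most two limit points, and is cyclic. In all these cases $b_\partial(V)\leq b(V)$.

In the remaining case the convex core $C\subset P_V$ has non-empty interior and finite volume, and $\area(\partial C)=4\pi b(V)$ by (F3). The ends of $C$ map into the cusps of $P$, so $C\cap\partial P_V$ is compact. This set contains the two-dimensional convex core of each component of $\partial P_V$ with non-trivial group. These cores are therefore compact, and the boundary groups are finitely generated. The cores are disjoint subsets of $\partial C$ of total area $2\pi b_\partial(V)$. The rest of $\partial C$ has area
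$$\alpha=4\pi b(V)-2\pi b_\partial(V)\geq0.$$

For $x\in P'$ let $\mu(x)$ be the number of points of $C$ over $x$. For $x\in\partial P'$ let $u(x)$ be the number of points of the two-dimensional cores over $x$. The variation of $\mu$ is at most the area of $\partial C\setminus\partial P_V$, and its trace counts the points of $C\cap\partial P_V$. Hence
$$\|D\mu\|+\int_{\partial P'}|\mu-u|\leq\alpha.$$
By Lemma \ref{poincare}, $\int_{\partial P'}|u-m|\leq C_0\alpha$ for some $m$.

Now $\area(\partial P')=4\pi|\chi(P)|n\geq4\pi n$, whereas $\int u\leq4\pi b(V)\leq2\pi n$. Since $u$ takes non-negative integer values, it vanishes on at least half of $\partial P'$. It follows that $|m|\area(\partial P')\leq2C_0\alpha$, and so
$$2\pi b_\partial(V)=\int_{\partial P'}u\leq3C_0\alpha=3C_0\big(4\pi b(V)-2\pi b_\partial(V)\big).$$
This is the required inequality, with $\delta=2/(3C_0+1)$.
\end{proof}

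We now fold actions on trees, following Stallings \cite{St}, Bestvina--Feighn \cite{BF} and Dunwoody \cite{Du}. Lemma \ref{peripheral} will prevent the vertex groups from growing.

\begin{proof}[Proof of Proposition \ref{linear}]
Let $r=\rk(\Gamma(\ell,q))$. We assume $r\leq\delta n/2$ and reach a contradiction, so that $\kappa=\delta/2$ works.

Let $\mathcal T$ be the tree dual to the preimage of $F$ in $\HH^3$. Color its vertices black and white, invariantly. The vertex stabilizers in $\Gamma(\ell,q)$ are the conjugates of the groups $\pi_1(P')$. A \textit{model} consists of:
\begin{itemize}
\item a group $L$ generated by $r$ elements, with a surjection $\varphi:L\to\Gamma(\ell,q)$;
\item a cocompact action of $L$ on a tree $Z$, with finitely generated vertex and edge stabilizers on which $\varphi$ is injective;
\item a $\varphi$-equivariant map $Z\to\mathcal T$ sending edges to edges.
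\end{itemize}
The tree $Z$ inherits the coloring. The \textit{weight} of a color is the sum of $b(V)$ over the vertex groups $V$ of that color in the quotient graph of groups. A suitably subdivided Cayley tree of the free group of rank $r$ gives a model in which both weights are zero.

\medskip
\noindent\textit{Step 1: folding at one color.}
We describe the move for black; the move for white is symmetric. Identify any two edges of $Z$ that share their black endpoint and have the same image in $\mathcal T$. These identifications are folds, so the result $Z'$ is a tree. No two black vertices are identified, and $Z'\to\mathcal T$ is injective on the edges at each black vertex.

Consequently, the orbits of edges at a black vertex with group $V$ correspond to distinct components of $\partial P_V$, and the edge groups are the corresponding boundary groups. They are finitely generated by Lemma \ref{peripheral}. As $L$ is finitely generated, so are the vertex stabilizers of $Z'$.

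Let $R\lhd L$ be generated by the elements of $\ker\varphi$ that fix a vertex of $Z'$. Since $R$ is generated by elliptic elements, $R\backslash Z'$ is a tree. The action of $L/R$ on it is a new model. This last operation replaces each white vertex group by its image under $\varphi$. It does not change the quotient graph, the black vertex groups or the edge groups.

\medskip
\noindent\textit{Step 2: the weights stay at most $r/\delta$.}
Suppose that the black weight is $x\leq r/\delta\leq n/2$, and fold at black. The black weight is unchanged. Let $y$ be the new white weight, and write $L$, $V$ and $E$ for the group, vertex groups and edge groups of the new model.

Each $V$ and $E$ has a finite classifying space of dimension at most two. So the rational homology of $L$ vanishes above degree three, and
$$H_3(L)=\ker\Big(\bigoplus H_2(E)\to\bigoplus H_2(V)\Big).$$
A black vertex group $V$ has $b(V)<n\leq b(\pi_1(P'))$, so it has infinite index in $\pi_1(P')$. Then $P_V$ is non-compact, $H_3(P_V,\partial P_V)=0$, and $H_2(\partial P_V)\to H_2(P_V)$ is injective. Each edge has exactly one black end, so $H_3(L)=0$. Therefore
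$$-\sum\chi(V)+\sum\chi(E)=-\chi(L)\leq\dim H_1(L)-1\leq r-1.$$

In a rooted spanning tree of the quotient graph, assign to each vertex other than the root its edge towards the root. If the vertex group is trivial, so is that edge group. Thus the number of trivial vertex groups exceeds the number of trivial edge groups by at most one, and we get
$$x+y-\sum b(E)\leq r.$$
By Lemma \ref{peripheral} at the black vertices, $\sum b(E)\leq(2-\delta)x$. Hence
$$y\leq r+(1-\delta)x\leq r/\delta.$$
Starting with the free model and folding alternately at black and white, we conclude that both weights are always at most $r/\delta\leq n/2$.

\medskip
\noindent\textit{Step 3: some weight reaches $n$.}
Take a vertex $z$ of the first tree, with image $v\in\mathcal T$. Choose finitely many elements $w$ of the free group whose images generate the stabilizer of $v$.

At any stage, the geodesic between the images of $z$ and $wz$ maps to a closed path in $\mathcal T$. If it has positive length, that path backtracks at some vertex, and the geodesic becomes shorter within two moves. So eventually every $w$ fixes the image of $z$. The vertex group there is then a full conjugate of some $\pi_1(P')$, and $b(\pi_1(P'))\geq n$. This contradicts Step 2.
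\end{proof}

\begin{proof}[Proof of Claim \ref{lower}]
Neither $\kappa$ nor $g$ depends on $\ell$. Choose $\ell$ with
$$\kappa\,|\PSL_2(\F_\ell)|\geq8g+15.$$
The cover of $N$ with group $\Gamma(\ell,q)$ is obtained from $B_q$ by gluing at most $|Q_q|$ pairs of boundary components. By Proposition \ref{linear},
$$\rk(\pi_1(B_q))\geq(8g+14)|Q_q|.$$
The boundary components of $B_q$ over the two copies of $S$ have total rank at most $4g|Q_q|$. Each boundary torus of $B_q$ has degree $q^2$ over a boundary torus of $N$, so there are at most $|Q_q|$ of them.

Let $D=D(X)$. We may assume $D>0$. Split $X$ along all walls and JSJ tori that are adjacent to a standard block, keeping only one of any two parallel tori. The standard blocks are among the vertex spaces. The edge groups are proper in the adjacent vertex groups, and their ranks add up to at most $(4g+2)D$.

In the universal cover of a block, distinct boundary components have stabilizers with trivial intersection. This holds because $S$ is acylindrical and $N$ is hyperbolic. Every edge of the Bass--Serre tree has an endpoint corresponding to a standard block, so every segment of length three has such a vertex in its interior. Its stabilizer is therefore trivial. By (F5) with $k=2$,
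$$5\rk(\pi_1(X))\geq(8g+14)D-2(4g+2)D=10D.$$
Hence $\rk(\pi_1(X))-1\geq D$, that is, $\rho(X)\geq\lambda(X)$.
\end{proof}

\section{SPLICING COVERS}

Every wall is non-separating, since $S$ is. For a cover $X$ of $M'$ with a chosen wall, let $X[n]$ be the union of $n$ consecutive copies of $X$ cut along that wall, inside the dual infinite cyclic cover.

\begin{lemma}\label{chain}
As $n\to\infty$, $\rk(\pi_1(X[n]))\leq n\rk(\pi_1(X))+O(1)$.
\end{lemma}

\begin{proof}
The group $\pi_1(X)$ is an HNN extension of $A=\pi_1(X[1])$ with stable letter $\tau$. Put $A_k=\tau^kA\tau^{-k}$, so that $\pi_1(X[n])\cong\langle A_1,\dots,A_n\rangle$.

Multiply the elements of a minimal generating set of $\pi_1(X)$ by powers of $\tau$ to obtain elements $a_1,\dots,a_r$ in the kernel of the dual map to $\Z$. This kernel is generated by the $A_k$, and also by the elements $a_{i,k}=\tau^ka_i\tau^{-k}$. So there is $m$ such that, for all $i$ and $k$,
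$$a_{i,k}\in\langle A_l:|l-k|\leq m\rangle,\qquad A_k<\langle a_{j,l}:1\leq j\leq r,\ |l-k|\leq m\rangle.$$
For $n>4m$ it follows that $\langle A_1,\dots,A_n\rangle$ is generated by the $a_{i,k}$ with $m<k\leq n-m$, together with the first $2m$ and the last $2m$ of the groups $A_k$.
\end{proof}

\begin{proof}[Proof of Claim \ref{splice}]
Passing to a cyclic cover dual to a wall preserves $\lambda$ and does not increase $\rho$. So we may assume that $d_i=\deg X_i>2/\varepsilon$ for $i=1,2$. Choose a wall $W$ of $X$, and walls $W_i\subset X_i$ covering it. They correspond to finite index subgroups $\Sigma_i$ of $\Sigma=\pi_1(W)$.

We first find a single cover of $X$ containing copies of both $W_1$ and $W_2$. Let $J$ be the hyperbolic JSJ piece of $X$ containing $W$. Choose $h\in\pi_1(J)$ such that $\Sigma$ and $h\Sigma h^{-1}$ generate their free product. The subgroup $\Delta=\Sigma_1*h\Sigma_2h^{-1}$ satisfies
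$$\Delta\cap\Sigma=\Sigma_1,\qquad \Delta\cap h\Sigma h^{-1}=h\Sigma_2h^{-1}.$$
By (F2), $\Delta$ is separable in $\pi_1(X)$. Separating it from finitely many coset representatives gives a finite index subgroup with the same two intersections. The corresponding cover $Y_0\to X$ has walls $W_1'$ and $W_2'$ that are isomorphic to $W_1$ and $W_2$ as covers of $W$.

Form $X_i[n_i]$ using the wall $W_i$. Cut $Y_0$ along $W_i'$ and insert $X_i[n_i]$, using these isomorphisms and respecting the two sides of $W$. If $W_1'=W_2'$, insert the two pieces one after the other. The result is a connected cover $Y\to X$.

The blocks of $Y$ are those of $Y_0$, together with $n_i$ copies of the blocks of $X_i$ for $i=1,2$. Using Lemma \ref{chain} and van Kampen's theorem for the last line, we have
\begin{align*}
\deg Y&=n_1d_1+n_2d_2+O(1),\\
D(Y)&\geq n_1d_1\lambda(X_1)+n_2d_2\lambda(X_2),\\
\rk(\pi_1(Y))&\leq n_1d_1\big(\rho(X_1)+\tfrac{\varepsilon}{2}\big)+n_2d_2\big(\rho(X_2)+\tfrac{\varepsilon}{2}\big)+O(1).
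\end{align*}
The error terms are bounded independently of $n_1$ and $n_2$. Let $n_1,n_2\to\infty$ in such a way that $n_1d_1/(n_1d_1+n_2d_2)\to a$. The claim follows.
\end{proof}

\section{UNIFORM CO-FINALNESS}

It remains to extend the congruence quotients of $\Gamma$ over the rest of $M$. The argument is the one Hempel used to prove residual finiteness (\cite{He}). We give the details because the quotient of $\Gamma$ is prescribed.

\begin{lemma}\label{extend}
Let $\gamma\in G\setminus\{1\}$. For almost all $p\in\mathcal P$ there is a finite index normal subgroup $K\lhd G$ with $\gamma\notin K$ and $K\cap\Gamma=\ker\pi_p$.
\end{lemma}

\begin{proof}
If $M=H$, take $K=\ker\pi_p$. Otherwise, write $\gamma$ as a reduced word in the JSJ graph of groups. Either $\gamma$ is a non-trivial element of a vertex group, or being reduced amounts to finitely many conditions $x\notin T$. Here $x$ lies in the group of a piece $J$, and $T$ is the group of a boundary torus of $J$. Such a $T$ is its own centralizer in $\pi_1(J)$, so each condition is witnessed by a commutator $[x,y]\neq1$ with $y\in T$. In either case we have marked finitely many non-trivial elements of the vertex groups.

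For almost all $p\in\mathcal P$, we now find a finite quotient of each $\pi_1(J)$ in which the marked elements survive and whose kernel meets each boundary torus group $T$ in $pT$. For $J=H$ we use $\pi_p$ and Lemma \ref{onto}(3).

Every other piece has a faithful complex matrix representation in which each $T$ is generated by $\exp\xi$ and $\exp\eta$, with $\xi,\eta$ commuting, nilpotent and linearly independent:
\begin{itemize}
\item For a hyperbolic piece, use the adjoint representations of the holonomy and of its complex conjugate.
\item For a Seifert piece with hyperbolic base, use a complete finite volume $\HH^2\times\mathbb R$ structure. Each $T$ is then generated by a translation of $\mathbb R$ and an element that is parabolic on $\HH^2$ and translates $\mathbb R$.
\item For the twisted interval bundle over the Klein bottle, use the affine action of its group on the Euclidean plane.
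\end{itemize}
The matrix entries, including those of $\xi$ and $\eta$, lie in a finitely generated subring of $\mathbb C$. Invert the denominators of the exponential series, a non-zero entry of $x-I$ for each marked element $x$, and a non-zero $2\times2$ minor expressing the independence of each pair $\xi,\eta$. For almost all $p$, the resulting ring maps to a finite field of characteristic $p$. As in Lemma \ref{onto}(3), reduction gives the desired quotient.

These quotients form a graph of finite groups with edge groups $T/pT$. The word for $\gamma$ remains reduced and non-trivial there, because the marked elements survive and the image of each $T$ is abelian. The fundamental group of this graph of groups is virtually free. So it has a finite quotient in which $\gamma$ survives and the vertex groups embed. Let $K$ be the kernel of the map from $G$ to this quotient.
\end{proof}

\begin{proof}[Proof of Claim \ref{cofinal}]
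Choose $p\in\mathcal P'$ so large that Lemma \ref{extend} applies, and that $p\nmid q$ whenever $B_q$ is a block of $X$. Let $K$ be given by the lemma. If a block of $X$ corresponds to a subgroup $U<\pi_1(B)$, then the blocks of $X_K$ above it correspond to $U\cap K=U\cap\ker\pi_p$. So every block above a copy of $B_q$ is a copy of $B_{qp}$, and $\lambda(X_K)\geq\lambda(X)$. If $X=M'$, every block of $X_K$ is a copy of $B_p$.
\end{proof}

\section{FINAL REMARKS}

A tower that is uniformly co-final in a finite index subgroup is uniformly co-final in the whole group. By Selberg's lemma, the interval of rank gradients and the interval of costs therefore exist for every lattice in $\mathrm{Isom}(\HH^3)$, with or without torsion.

Our answer to Question \ref{which} is incomplete in two respects. First, the covers produced by splicing need not be regular.

\begin{question}
If $M$ has a hyperbolic piece, is every sufficiently small $t>0$ the rank gradient of a co-final tower of regular covers?
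\end{question}

Regular towers do give infinitely many values. Let $\{G_j\}$ be the normal tower of Theorem \ref{main}, and let $K\lhd G$ have finite index. Then $\rk(G_j)\leq\rk(G_j\cap K)+[G:K]$, so the tower $\{G_j\cap K\}$ still has positive rank gradient. This gradient is at most $\rk(K)/[G:K]$, which can be made arbitrarily small by virtual fibering.

Second, our constant $c$ comes from subgroup separability and expansion, and we do not claim that it is optimal.

\begin{question}
Is the set of all rank gradients of uniformly co-final towers over $M$ an interval? If so, what is its right endpoint?
\end{question}

\end{document}
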